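\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[linesnumbered,boxed]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Dimension-Free Agnostic Learning of Distributions on a Given Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to fit a graphical model on a given tree $T$ to misspecified and adversarially corrupted data while losing only a universal constant factor. Let $\mu$ be any distribution on $\Sigma^n$, let $\OPT$ be its squared Hellinger distance from the $T$-structured distributions, and suppose an adversary replaces a $\rho$ fraction of the samples. Our algorithm returns a $T$-structured distribution within squared Hellinger distance $O(\OPT+\rho+\eps)$ of $\mu$. It runs in time $\poly(n,1/\eps)$ for every fixed alphabet, and it extends to Bayes nets of bounded treewidth. Nothing is assumed about the conditional probabilities, whereas earlier dimension-free guarantees required independence, weak interactions, or probabilities bounded away from zero. The main ingredients are a semidefinite program rounded by medians and a maximal inequality for branching submartingales. We also show that marginals on $o(\log n/\log\log n)$ coordinates do not suffice for this task.
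\end{abstract}

\section{Introduction}

Tree-structured models are popular because they are easy to fit and easy to query. They are rarely believed to be exactly right. Chow and Liu \cite{CL68} proposed them as approximations to arbitrary distributions, so it matters how well they can be fitted when the data do not come from the model.

Bhattacharyya, Gayen, Price and Vinodchandran \cite{BGPV21} gave finite-sample bounds for both halves of the problem: choosing a tree, and choosing the best distribution on that tree. Their bounds need no condition on the parameters. They measure misspecification in KL divergence, however, and this gives no protection against outliers. Let the true distribution be the point mass at $0^n$, let the tree be a path, and replace a $\rho$ fraction of the samples by uniformly random bit strings. The Markov chain estimated by counting leaves state $0$ with probability about $\rho/4$ at each step. Its total variation error tends to $1$ once $\rho\gg 1/n$.

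Hypothesis selection by robust tests avoids this loss of a factor $n$ \cite{Bir06}, but takes exponential time. Cheng, Diakonikolas, Kane and Stewart \cite{CDKS18} avoid it in polynomial time when the graph is known, provided that every conditional probability and every parent configuration has probability bounded away from zero. That excludes rare states, absorbing states and near-deterministic transitions. To our knowledge, no efficient algorithm with dimension-free error was known even for the class of all two-state Markov chains.

We work with the squared Hellinger distance
\[
H^2(P,Q)=\frac12\sum_x\Big(\sqrt{P(x)}-\sqrt{Q(x)}\Big)^2,
\]
which satisfies $H^2\le\TV\le\sqrt2\,H$. A \emph{$\rho$-corrupted sample} of size $N$ from $\mu$ is obtained by drawing $N$ independent points and letting an adversary, who sees them all, replace at most $\rho N$.

\subsection{Our Contributions}

Our main result is a constant-factor agnostic learner for every given tree, with no assumption on the parameters.

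\begin{theorem}\label{thm:tree}
There is a universal constant $C$ such that the following holds. Let $T$ be a tree on $n$ vertices, let $\mu$ be any distribution on $\Sigma^n$, and let $\OPT=\min_P H^2(\mu,P)$ over $T$-structured $P$. Given $T,\eps,\delta$ and a $\rho$-corrupted sample from $\mu$, one can compute a $T$-structured $R$ such that
\[
H^2(\mu,R)\le C(\OPT+\rho+\eps)
\]
with probability $1-\delta$. The sample size and running time are $\poly(n^{\log|\Sigma|},1/\eps,\log(1/\delta))$.
\end{theorem}

The algorithm is told neither $\OPT$ nor $\rho$. The dependence on both is optimal up to the constant; for $\rho$, note that the adversary can erase an event of probability $\rho/2$. If $\mu$ is itself $T$-structured, the total variation error is $O(\sqrt{\rho+\eps})$.

The guarantee extends beyond trees. Recall that the moral graph of a DAG makes each vertex and its parents a clique.

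\begin{theorem}\label{thm:tw}
Theorem~\ref{thm:tree} holds, again with a universal constant, for Bayes nets on any given DAG whose moral graph has treewidth $\omega$. The sample size and running time are $\poly(n^{(\omega+1)\log|\Sigma|},1/\eps,\log(1/\delta))$.
\end{theorem}

Both theorems come from a result about \emph{question trees}, which are decision trees in which one answer may trigger several independent follow-up questions (Definition~\ref{def:qt}).

\begin{theorem}\label{thm:qt}
Fix a question tree with $M$ questions, and let $\OPT=\min_P H^2(\mu,P)$ over models $P$ on it. From a $\rho$-corrupted sample of size $N=\Theta(M^2\eps^{-2}\log(2M/\delta))$, one can compute in time $\poly(N)$ a model $Q$ with $H^2(\mu,Q)=O(\OPT+\rho+\eps)$, with probability $1-\delta$.
\end{theorem}

The model $Q$ need not be Markov on the original graph. We repair this with a projection step that works for every DAG.

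\begin{theorem}\label{thm:proper}
Let $G$ be a DAG with $n$ vertices and in-degree at most $d$. Suppose we can sample from a distribution $Q$ on $\Sigma^n$ and compute the $Q$-probability of product sets. In time $\poly(n,|\Sigma|^{d+1},1/\eps,\log(1/\delta))$ we can find a Bayes net $R$ on $G$ such that, with probability $1-\delta$,
\[
H^2(Q,R)=O\Big(\min_{P\text{ on }G}H^2(Q,P)+\eps\Big).
\]
\end{theorem}

On a tree, our algorithm uses statistics of $O(\log n)$ coordinates at a time. This is nearly necessary.

\begin{theorem}\label{thm:lb}
Fix $\rho\in(0,1)$. For infinitely many $n$ there are a tree $T$ on $n$ vertices, $T$-structured distributions $P,P'$ over four letters, and a distribution $\mu$, such that $\TV(\mu,P)\le\rho$ and $\TV(P,P')\ge1/2$, while the marginals of $\mu$ and $P'$ on every set of $r=\Omega(\log n/\log\log n)$ coordinates are superpolynomially close in total variation.
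\end{theorem}

We do not recover the graph: it is part of the input in all our algorithms. Theorem~\ref{thm:tree} is thus a robust counterpart of the fixed-structure theorem of \cite{BGPV21}. The corresponding question for an unknown tree is not settled here.

\subsection{Related Work}

Near-optimal sample bounds for Chow-Liu on uncorrupted data appear in \cite{BGPV21,DP21}. Boix-Adser\`a, Bresler and Koehler \cite{BBK21} learn tree Ising models robustly, but measure error only on small marginals.

Efficient robust estimation with dimension-free error began with \cite{DKK16}; see also the concurrent work \cite{LRV16}. For arbitrary binary product distributions, \cite{DKK16} obtain total variation error $O(\sqrt{\rho\log(1/\rho)})$, improved to $O(\rho\log(1/\rho))$ in \cite{ADKL25}. For binary Bayes nets on a known DAG, \cite{CDKS18} obtain error $O(\rho\sqrt{\log(1/\rho)}/(\alpha c))$, where $c$ is the smallest conditional probability and $\alpha$ the smallest probability of a parent configuration. Cheng and Lin \cite{CL21} give a nearly linear-time version. These are the results closest to ours. They allow any DAG, use fewer samples and have a better total variation rate when $\alpha$ and $c$ are constants, but are vacuous when $\alpha c\le\rho$. Ising models are treated under Dobrushin's condition in \cite{DKSS21}.

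Rohatgi, Block, Huang, Krishnamurthy and Foster \cite{RBH25} study the same approximation factor for sequence models. They show that next-token prediction objectives lose a factor linear in the sequence length, and give computational barriers for autoregressive linear models. Theorem~\ref{thm:tree} shows that a constant factor is attainable efficiently for time-inhomogeneous Markov chains over a fixed alphabet.

We borrow several ideas. Question trees are essentially AND/OR search trees \cite{DM07}, and building shallow ones from separators is classical \cite{BGHK95}. Comparing a pseudo-solution with the truth on the samples they share is the basis of the sum-of-squares approach to robust estimation \cite{HL18,KSS18}. Lemma~\ref{lem:chain} is a form of known bounds on the Hellinger process \cite{JS03,FHQR24}.

\section{Proof Overview}

\subsection{Rare States}

A rare state can be \emph{flooded}: most samples that visit it are outliers. A single outlier can visit many rare states, while each clean sample visits a different one. A small number of outliers can then corrupt a row of the conditional probability table that almost every clean sample uses somewhere. Nor can we discard every sample that visits many rare states, since a tree model may legitimately have rare events with widespread effects.

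We therefore stop pooling samples that reach a state in different ways. We reveal the value of a centroid of $T$, recurse on the remaining components, and keep separate parameters for each history of revealed values. This gives a question tree of polynomial size. Its events can still be flooded, but we will show that a typical clean sample reaches none that are.

\subsection{The Overlap}

A \emph{fit} is a model together with weights on the sample that pass first- and second-moment tests under that model. The truth provides one fit. Given a second, multiply the two weight vectors. Let $g$ be the mass that the product gives to an event, and let $p$ and $t$ be the probabilities of the event under the two models. The \emph{overlap}
\[
h=\frac{g^2}{pt}\in[0,1]
\]
is near $1$ only if both fits explain the event by essentially the same samples.

We show that $h$ is a submartingale under the true model, and that its squared increments, summed over the \emph{whole} question tree, have expectation $O(\OPT+\rho+\eps)$. A sample follows many branches at once, so Doob's inequality does not apply directly. Lemma~\ref{lem:max} is a substitute with no dependence on depth or branching.

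\subsection{Relaxation and Rounding}

Finding a fit is not a convex problem. However, the argument above is quadratic in the weights and uses the parameters of only one question at a time. It therefore applies to a semidefinite relaxation with one moment matrix for each question and each guess of the probabilities of its answers. A solution gives a distribution over each parameter, a small part of which may be arbitrary, so we take the median. A linear program, also rounded by medians, then returns us to the original graph.

\subsection{Questions}

The main question left open is whether a comparable guarantee, possibly with an improper hypothesis, can be achieved efficiently when both the tree and the parameters are unrestricted and unknown. For a known tree, we do not know whether near-linear sample size suffices for an efficient algorithm, or whether the time can be polynomial in $|\Sigma|$. We also do not know whether total variation error near-linear in $\rho$ is achievable.

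\subsection{Organization}

Section~\ref{sec:prelim} defines question trees, and Section~\ref{sec:max} proves the maximal inequality. Section~\ref{sec:learn} proves Theorem~\ref{thm:qt}. Section~\ref{sec:proper} proves Theorems~\ref{thm:proper}, \ref{thm:tree} and~\ref{thm:tw}, and Section~\ref{sec:lb} proves Theorem~\ref{thm:lb}.

\section{Notation and Preliminaries}\label{sec:prelim}

Write $\Sigma=\{1,\dots,k\}$, with $n,k\ge2$ and $\eps,\delta\in(0,1)$. Constants in $O(\cdot)$ are universal unless stated otherwise. For $\theta,\theta'\in[0,1]$, $H^2(\theta,\theta')$ refers to the two Bernoulli distributions. It increases as $\theta'$ moves away from $\theta$. We use freely that $H$ is a metric, that $H^2\le\chi^2/2$, and that KL divergence is at most $\chi^2$.

\begin{definition}\label{def:qt}
A \emph{question tree} has questions $c=1,\dots,M$, each with two \emph{answers} $c0$ and $c1$. Its \emph{nodes} are the answers and a root $\varnothing$. Each question has a parent node $e(c)$, which is the root or an answer to an earlier question. Several questions may share a parent.

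A \emph{transcript} is formed by going through the questions in order and answering those whose parent has been reached. The root and the chosen answers are \emph{reached}. A \emph{model} $P$ with parameters $\theta\in[0,1]^M$ is the distribution on transcripts in which question $c$, if asked, is answered $1$ with probability $\theta_c$ regardless of the history.
\end{definition}

In Theorem~\ref{thm:qt}, $\mu$ is an arbitrary distribution on transcripts. Let $E_e$ be the event that node $e$ is reached, and call $p_e=P(E_e)$ its \emph{mass}. The event $E_{e(c)}$ is the disjoint union of $E_{c0}$ and $E_{c1}$.

The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:compile}
Let $G$ be a DAG whose moral graph has treewidth $\omega$. Put $s=\omega+1$, or $s=1$ if $G$ is a rooted tree, and $M_0=n(2n)^{s\log_2k}$. In time $\poly(M_0)$ we can build a question tree with at most $M_0$ questions whose transcripts correspond bijectively to $\Sigma^n$, such that every Bayes net on $G$ is a model. Under any model, probabilities of product sets can be computed in time $\poly(M_0)$.
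\end{lemma}

\begin{lemma}\label{lem:chain}
Let $P,Q$ be distributions on finite sequences $(x_1,\dots,x_m)$, given by kernels $P_i(\cdot\mid x_{<i})$ and $Q_i(\cdot\mid x_{<i})$. Let $S(x)=\sum_iH^2(P_i(\cdot\mid x_{<i}),Q_i(\cdot\mid x_{<i}))$. Then
\[
\tfrac1{10}\,\E_P\min(1,S)\le H^2(P,Q)\le12\,\E_P\min(1,S).
\]
\end{lemma}

\section{A Maximal Inequality}\label{sec:max}

\begin{lemma}\label{lem:max}
Let $P$ be a model. Assign $u_e\ge0$ to each node of positive mass, with $u_\varnothing>0$, so that $\sum_bp_{cb}u_{cb}\ge p_{e(c)}u_{e(c)}$ for every question $c$. Let
\[
V=\sum_c\sum_{b\in\{0,1\}}p_{cb}\,(u_{cb}-u_{e(c)})^2 .
\]
Then the probability under $P$ of reaching some node with $u_e=0$ is at most $4V/u_\varnothing^2$.
\end{lemma}

\begin{proof}
Discard the nodes of mass zero. Let $\pi_e$ be the probability, given $E_e$, that $u$ is positive on all reached nodes at or below $e$. Let $V_e$ be the contribution to $V$ of the questions below $e$, divided by $p_e$. With $\theta_{cb}=p_{cb}/p_{e(c)}$, every node with $u_e>0$ satisfies
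\begin{equation}\label{eq:rec}
\pi_e=\prod_{c:\,e(c)=e}\ \sum_b\theta_{cb}\pi_{cb},
\qquad
V_e=\sum_{c:\,e(c)=e}\ \sum_b\theta_{cb}\big[(u_{cb}-u_e)^2+V_{cb}\big].
\end{equation}
We prove by induction from the leaves that $\log(1/\pi_e)\le4V_e/u_e^2$ whenever $u_e>0$. The lemma follows since $1-\pi_\varnothing\le\log(1/\pi_\varnothing)$.

Let $\psi(r)=r^2$ on $[0,1]$ and $\psi(r)=2r-1$ for $r\ge1$. This function is convex, increasing and $2$-Lipschitz, and $\psi(r)\le r^2$. Fix a question $c$ with parent $e$, and put
\[
r_b=u_{cb}/u_e,\qquad Z=\sum_b\theta_{cb}\psi(r_b),\qquad \nu_b=\theta_{cb}\psi(r_b)/Z .
\]
Since $\sum_b\theta_{cb}r_b\ge1$, Jensen's inequality gives $Z\ge1$. Hence $\nu_b\le\theta_{cb}r_b^2$. Bounding KL divergence by $\chi^2$ gives
\[
\sum_b\nu_b\log\frac{\nu_b}{\theta_{cb}}
\le\frac1{Z^2}\sum_b\theta_{cb}(\psi(r_b)-Z)^2
\le\sum_b\theta_{cb}(\psi(r_b)-1)^2
\le4\sum_b\theta_{cb}(r_b-1)^2 .
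\]
If $\nu_b>0$ then $u_{cb}>0$, so the induction hypothesis applies to $cb$. By concavity of the logarithm,
\begin{align*}
-\log\sum_b\theta_{cb}\pi_{cb}
&\le\sum_{b:\,\nu_b>0}\nu_b\Big(\log\frac{\nu_b}{\theta_{cb}}+\frac{4V_{cb}}{u_{cb}^2}\Big)
\le\frac4{u_e^2}\sum_b\theta_{cb}\big[(u_{cb}-u_e)^2+V_{cb}\big].
\end{align*}
Summing over $c$ and using \eqref{eq:rec} completes the induction.
\end{proof}

\section{Robust Learning of Question Trees}\label{sec:learn}

\paragraph{Setup.}
Let $y_1,\dots,y_N$ be the corrupted sample. For $z\in\mathbb R^N$ and a function $f$ on transcripts, write
\[
\ip zf=\frac1N\sum_jz_jf(y_j),\qquad\|z\|^2=\frac1N\sum_jz_j^2 .
\]
Vectors in $\mathbb R^N$ are multiplied entrywise. A fraction with denominator zero is read as zero.

Let $K=\lceil M/\eps\rceil$. A \emph{grid model} is a model whose masses are all multiples of $1/K$. A \emph{guess} is a pair $\mathbf t=(t_0,t_1)$ of nonnegative multiples of $1/K$ with $t_0+t_1\le1$. Define
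\[
\phi_{c,\mathbf t}=\sqrt{\frac{t_0t_1}{t_0+t_1}}\ \Big(\frac{\one_{E_{c1}}}{t_1}-\frac{\one_{E_{c0}}}{t_0}\Big).
\]
Then $\phi_{c,\mathbf t}^2\le K$. Put $t=t_0+t_1$, $a_b=\ip z{\one_{E_{cb}}}$ and $a=a_0+a_1$. If $a_b=0$ whenever $t_b=0$, expanding the squares gives
\begin{equation}\label{eq:var}
\ip z{\phi_{c,\mathbf t}}^2
=\sum_bt_b\Big(\frac{a_b}{t_b}-\frac at\Big)^2
=\sum_b\frac{a_b^2}{t_b}-\frac{a^2}t .
\end{equation}

For a grid model $P$, let $\phi_c=\phi_{c,(p_{c0},p_{c1})}$. Under $P$, each $\phi_c$ has mean zero given the earlier answers, and has second moment $1$ unless it vanishes identically. So the nonzero $\phi_c$ are orthonormal in $L^2(P)$.

\subsection{Completeness}

\begin{definition}
An \emph{$\eta$-fit} is a grid model $P$ and a vector $w\in[0,1]^N$ such that:
\begin{enumerate}
\item[(F1)] $\|1-w\|^2\le\eta$;
\item[(F2)] $\ip w{\one_{E_e}}\le p_e$ for every node $e$;
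\item[(F3)] $\sum_c\ip w{\phi_c}^2\le\eta$;
\item[(F4)] $\sum_c\ip{zw}{\phi_c}^2\le2\|z\|^2$ for every $z\in\mathbb R^N$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:complete}
Let $\xi=2(\OPT+\rho+\eps)$, and assume $\xi\le1$. There is a grid model $P$ with $H^2(\mu,P)\le\xi$. For $N$ as in Theorem~\ref{thm:qt}, with probability $1-\delta$ there is a $w^*$ such that $(P,w^*)$ is a $35\xi$-fit.
\end{lemma}

\begin{proof}
Round an optimal model from the root down. If the parent of $c$ has received mass $t>0$, move $\theta_c$ by at most $1/(Kt)$ so that $t\theta_c$ is a multiple of $1/K$. Let $P$ be the result, and couple it with the optimal model question by question. The first disagreement occurs at $c$ with probability at most $t\cdot1/(Kt)$. So the two models are within total variation distance $M/K\le\eps$, and $H^2(\mu,P)\le\xi$.

Let $r=\min(1,P/\mu)$ and $r'=\min(1,\mu/P)$. Since $1-r\le2(1-\sqrt r)$, and likewise for $r'$,
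\[
\E_\mu(1-r)^2\le8\xi,\qquad\E_P(1-r')^2\le8\xi .
\]
Write $\phi=(\phi_c)_c$, and let $|\cdot|$ be the Euclidean norm on $\mathbb R^M$. As $r\mu=r'P\le P$, we have $\E_\mu[r\one_{E_e}]\le p_e$ and $\E_\mu[r^2\phi\phi^\top]\preceq I$. By Bessel's inequality,
\[
|\E_\mu[r\phi]|^2=|\E_P[(1-r')\phi]|^2\le8\xi .
\]

Let $\wh\E$ denote the average over the sample before corruption. With probability $1-\delta$, all of the following hold.
\begin{enumerate}
\item[(a)] $\wh\E(1-r)^2\le16\xi$, by a Chernoff bound.
\item[(b)] $\wh\E[r\one_{E_e}]\le(1+\sqrt\xi)p_e$ for all $e$. This holds almost surely if $p_e=0$. Otherwise $p_e\ge1/K$, and a Chernoff bound gives failure probability at most $e^{-\xi N/(3K)}$.
\item[(c)] $|\wh\E[r\phi]-\E_\mu[r\phi]|^2\le\eps$. Each coordinate of $r\phi$ has variance at most $1$ and magnitude at most $\sqrt K$. By Bernstein's inequality, its average deviates by more than $\sqrt{\eps/M}$ with probability at most $2e^{-\Omega(\eps N/M)}$.
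\item[(d)] $\wh\E[r^2\phi\phi^\top]\preceq2I$. The matrix Chernoff bound \cite{Tro12} says that an average of $N$ i.i.d.\ positive semidefinite $M\times M$ matrices, with norm at most $B$ and mean at most $I$, has norm above $2$ with probability at most $M(e/4)^{N/B}$. Here $B=MK$.
\end{enumerate}

Set $w_j^*=(1-\sqrt\xi)\,r(y_j)$ if sample $j$ was not replaced, and $w_j^*=0$ otherwise. By (a), $\|1-w^*\|^2\le\rho+2\xi+32\xi\le35\xi$. Property (F2) follows from (b), and (F4) follows from (d) and Cauchy--Schwarz. Also by (d), the replaced samples contribute a vector of length at most $\sqrt{2\rho}$ to $\wh\E[r\phi]$. With (c), the left side of (F3) is at most $(\sqrt{8\xi}+\sqrt\eps+\sqrt{2\rho})^2\le35\xi$.
\end{proof}

\subsection{The Semidefinite Program}

From now on $w=(w_1,\dots,w_N)$ is a vector of indeterminates. A \emph{moment functional} is a linear map $L$ from polynomials of degree at most two in $w$ to $\mathbb R$, with $L[q^2]\ge0$ for every affine $q$. Equivalently, it is a positive semidefinite matrix of order $N+1$. It satisfies Cauchy--Schwarz, and it is nonnegative on every quadratic that is nonnegative on $\mathbb R^N$.

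The unknowns are a number $\eta$, a moment functional $L$, and a moment functional $L_{c,\mathbf t}$ for each question and each guess. Informally, $L_{c,\mathbf t}$ is the part of $L$ on which the answers to $c$ have masses $\mathbf t$. We minimize $\eta$ subject to the following constraints.
\begin{enumerate}
\item[(S0)] $L[1]=1$, and $\sum_{\mathbf t}L_{c,\mathbf t}=L$ for all $c$. If $e(c)=\varnothing$, then $L_{c,\mathbf t}=0$ unless $t_0+t_1=1$. If $e(c)=c'b$, then for every $t$,
\[
\sum_{\mathbf t:\ t_0+t_1=t}L_{c,\mathbf t}=\sum_{\mathbf t':\ t'_b=t}L_{c',\mathbf t'} .
\]
\item[(S1)] $L[\|1-w\|^2]\le\eta$.
\item[(S2)] $L_{c,\mathbf t}[qq']\ge0$ for all $q,q'$ in the list
\[
1,\qquad w_j,\quad 1-w_j\quad(j\le N),\qquad t_b-\ip w{\one_{E_{cb}}}\quad(b=0,1).
\]
\item[(S3)] $\sum_{c,\mathbf t}L_{c,\mathbf t}[\ip w{\phi_{c,\mathbf t}}^2]\le\eta$.
\item[(S4)] $\sum_{c,\mathbf t}L_{c,\mathbf t}[\ip{zw}{\phi_{c,\mathbf t}}^2]\le2\|z\|^2$ for every $z\in\mathbb R^N$.
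\end{enumerate}
Constraint (S4) is a single $N\times N$ linear matrix inequality, so this is a semidefinite program of size $\poly(M,K,N)$. An $\eta$-fit $(P,w^*)$ gives a feasible solution: let $L_{c,\mathbf t}$ be evaluation at $w^*$ when $\mathbf t=(p_{c0},p_{c1})$, and zero otherwise.

\begin{algorithm}[ht]
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\caption{Robust learning on a question tree}\label{alg}
\Input{A question tree, accuracy $\eps$, and transcripts $y_1,\dots,y_N$}
\Output{A model $Q$}
Minimize $\eta$ subject to (S0)--(S4)\;
\For{every question $c$}{
$\lambda_c\gets$ the distribution on guesses with $\lambda_c(\mathbf t)=L_{c,\mathbf t}[1]$\;
$\wh\theta_c\gets$ a median of $t_1/(t_0+t_1)$ under $\lambda_c$\;
}
\KwRet{the model $Q$ with parameters $\wh\theta$}
\end{algorithm}

As is customary, we analyze an exact solution.\footnote{By (S0) and (S2), all matrix entries lie in $[0,1]$. The ellipsoid method returns positive semidefinite matrices satisfying the other constraints up to an exponentially small error. This perturbs the estimates below by exponentially small amounts: ignore guesses of negligible weight, and restore the submartingale property by adding to $u_e$ a negligible multiple of the depth of $e$.}

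\subsection{Soundness}

\begin{lemma}\label{lem:sound}
If $(P,w^*)$ is an $\eta$-fit, then the output of Algorithm~\ref{alg} satisfies $H^2(P,Q)=O(\eta)$.
\end{lemma}

We may assume $\eta\le1/40000$. By optimality, the computed functionals satisfy (S0)--(S4) with this value of $\eta$. Define the affine polynomials
\[
g_e=\ip{ww^*}{\one_{E_e}},\qquad\alpha_e=g_e/p_e .
\]
For a question $c$ with parent $e$ and a guess $\mathbf t$, put $t=t_0+t_1$ and
\[
\sigma_{cb}=g_{cb}/t_b,\qquad\sigma_e=g_e/t .
\]
For a quadratic $F_{\mathbf t}$ whose coefficients depend on the guess, write $\mathsf E_c[F]=\sum_{\mathbf t}L_{c,\mathbf t}[F_{\mathbf t}]$. This operator also satisfies Cauchy--Schwarz.

By (F2), each of the polynomials $g_{cb}$,
\begin{align*}
p_{cb}-g_{cb}&=\big(p_{cb}-\ip{w^*}{\one_{E_{cb}}}\big)+\ip{(1-w)w^*}{\one_{E_{cb}}},\\
t_b-g_{cb}&=\big(t_b-\ip{w}{\one_{E_{cb}}}\big)+\ip{(1-w^*)w}{\one_{E_{cb}}}
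\end{align*}
is a nonnegative combination of the list in (S2), and so are their sums over $b$. Hence, at each of the nodes $e,c0,c1$,
\begin{equation}\label{eq:pos}
L_{c,\mathbf t}[qq']\ge0\quad\text{for all }q,q'\in\{1,\ \alpha,\ 1-\alpha,\ \sigma,\ 1-\sigma\}.
\end{equation}

Zero masses cause no difficulty. If $p_{cb}=0$, then $g_{cb}$ is the zero polynomial by (F2). If $t_b=0$, then both $g_{cb}$ and $-g_{cb}$ are nonnegative combinations of the list. In that case $L_{c,\mathbf t}[g_{cb}^2]=0$, so $L_{c,\mathbf t}[g_{cb}\,q]=0$ for every affine $q$. Thus \eqref{eq:var} with $z=ww^*$ may always be used inside $L_{c,\mathbf t}$.

\begin{claim}\label{clm:energy}
For a question $c$ with parent $e$, let
\[
A_c=L\Big[\sum_bp_{cb}(\alpha_{cb}-\alpha_e)^2\Big],\qquad
B_c=\mathsf E_c\Big[\sum_bt_b(\sigma_{cb}-\sigma_e)^2\Big].
\]
Then $\sum_cA_c\le6\eta$ and $\sum_cB_c\le6\eta$.
\end{claim}

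\begin{proof}
By \eqref{eq:var}, $A_c=L[\ip{ww^*}{\phi_c}^2]$ and $B_c=\mathsf E_c[\ip{ww^*}{\phi_{c,\mathbf t}}^2]$. Writing $ww^*=w^*-(1-w)w^*$, properties (F3) and (F4) give
\[
\sum_c\ip{ww^*}{\phi_c}^2\le2\eta+4\|1-w\|^2\qquad\text{for all }w\in\mathbb R^N .
\]
Apply $L$ and (S1) to get the first bound. For the second, write $ww^*=w-(1-w^*)w$. Then (S3), and (S4) with $z=1-w^*$, give $\sum_cB_c\le2\eta+4\|1-w^*\|^2\le6\eta$.
\end{proof}

Define the overlap by $h_\varnothing=L[g_\varnothing^2]$ and $h_{cb}=\mathsf E_c[\alpha_{cb}\sigma_{cb}]$. By (S0), we also have $h_e=\mathsf E_c[\alpha_e\sigma_e]$ for every question $c$ with parent $e$. By \eqref{eq:pos}, $0\le h_e\le1$. Call a node \emph{good} if $h_e>0.95$.

\begin{claim}\label{clm:good}
With probability $1-O(\eta)$ under $P$, every reached node is good.
\end{claim}

\begin{proof}
Fix $c$ with parent $e$. Since $p_eh_e=\mathsf E_c[g_e^2/t]$ and $p_{cb}h_{cb}=\mathsf E_c[g_{cb}^2/t_b]$, identity \eqref{eq:var} gives
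\begin{equation}\label{eq:sub}
\sum_bp_{cb}h_{cb}-p_eh_e=B_c\ge0 .
\end{equation}
Next, for $p_{cb}>0$, split the increment as
\[
h_{cb}-h_e=\mathsf E_c[(\alpha_{cb}-\alpha_e)\sigma_e]+\mathsf E_c[\alpha_{cb}(\sigma_{cb}-\sigma_e)] .
\]
By \eqref{eq:pos}, $\mathsf E_c[\sigma_e^2]\le1$, so the square of the first term is at most $L[(\alpha_{cb}-\alpha_e)^2]$. Guesses with $t_b=0$ contribute nothing to the second term, so its square is at most
\[
\mathsf E_c\Big[\frac{\alpha_{cb}^2}{t_b}\Big]\,\mathsf E_c[t_b(\sigma_{cb}-\sigma_e)^2]
=\frac{h_{cb}}{p_{cb}}\,\mathsf E_c[t_b(\sigma_{cb}-\sigma_e)^2].
\]
Using $h_{cb}\le1$ and Claim~\ref{clm:energy}, we obtain
\begin{equation}\label{eq:V}
\sum_c\sum_bp_{cb}(h_{cb}-h_{e(c)})^2\le2\sum_c(A_c+B_c)\le24\eta .
\end{equation}

At the root, $1-g_\varnothing=\frac1N\sum_j\big((1-w_j)+w_j(1-w_j^*)\big)$. So (S1), (F1) and $L[w_j]\le1$ give $L[g_\varnothing]\ge1-2\sqrt\eta\ge0.99$. Hence $h_\varnothing\ge L[g_\varnothing]^2\ge0.98$.

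Let $u_e=\max(h_e-0.95,0)$. This is a convex, nondecreasing, $1$-Lipschitz function of $h_e$. By \eqref{eq:sub} and \eqref{eq:V}, Lemma~\ref{lem:max} applies with $V\le24\eta$ and $u_\varnothing\ge0.03$.
\end{proof}

\begin{claim}\label{clm:median}
If the parent $e$ of $c$ is good, then $p_e\,H^2(\theta_c,\wh\theta_c)\le16(A_c+B_c)$.
\end{claim}

\begin{proof}
Draw $\mathbf t$ from $\lambda_c$. For affine $q$, write $\bar q=L_{c,\mathbf t}[q]/\lambda_c(\mathbf t)$. By \eqref{eq:pos}, the random variables $\bar\alpha_e$ and $\bar\sigma_e$ lie in $[0,1]$ and have means at least $h_e>0.95$. So with probability at least $0.8$, both are at least $1/2$. Let
\[
D=\sum_bp_{cb}(\bar\alpha_{cb}-\bar\alpha_e)^2,\qquad
D'=\sum_bt_b(\bar\sigma_{cb}-\bar\sigma_e)^2 .
\]
Since $\lambda_c(\mathbf t)\,\bar q^2\le L_{c,\mathbf t}[q^2]$, the mean of $D+D'$ is at most $A_c+B_c$. So $D+D'\le4(A_c+B_c)$ with probability at least $3/4$. Both events hold with probability at least $0.55$.

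Fix a guess for which they hold, and let $\gamma=\bar g_{c1}/\bar g_e\in[0,1]$. For the Bernoulli distributions with parameters $\gamma$, $\theta_c$ and $t_1/t$,
\[
\chi^2(\gamma\,\|\,\theta_c)=\frac{D}{p_e\bar\alpha_e^2},\qquad
\chi^2(\gamma\,\|\,t_1/t)=\frac{D'}{t\bar\sigma_e^2}=\frac{D'}{p_e\bar\alpha_e\bar\sigma_e}.
\]
Both denominators are at least $p_e/4$. By the triangle inequality and $H^2\le\chi^2/2$,
\[
H^2(\theta_c,t_1/t)\le4(D+D')/p_e\le16(A_c+B_c)/p_e .
\]
The parameters within this distance of $\theta_c$ form an interval. It contains $t_1/t$ with probability greater than $1/2$, so it contains every median.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Apply Lemma~\ref{lem:chain} to the sequence of answers, with a blank symbol for unasked questions. Then $S$ is the sum of $H^2(\theta_c,\wh\theta_c)$ over the asked questions. By the three claims,
\[
\E_P\min(1,S)\le P(\text{some reached node is not good})+\sum_{c:\ e(c)\text{ good}}p_{e(c)}H^2(\theta_c,\wh\theta_c)=O(\eta).\qedhere
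\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qt}]
If $\xi=2(\OPT+\rho+\eps)>1$, there is nothing to prove. Otherwise Lemmas~\ref{lem:complete} and~\ref{lem:sound} give $H^2(\mu,P)\le\xi$ and $H^2(P,Q)=O(\xi)$, so $H^2(\mu,Q)=O(\xi)$.
\end{proof}

\section{Distribution Recovery on the Given Graph}\label{sec:proper}

\subsection{Hellinger Projection}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Reveal $x\in\Sigma^n$ in a topological order of $G$, asking ``is $x_v=a$?'' for $a=1,\dots,k-1$ until $x_v$ is determined. A Bayes net $R_\theta$ on $G$ is specified by one Bernoulli parameter $\theta_\kappa$ for each triple $\kappa=(v,x_{\mathrm{pa}(v)},a)$. There are at most $nk^{d+1}$ triples.

Let $A(x)$ be the set of triples used while revealing $x$. For $\kappa\in A(x)$, let $q_\kappa(x)$ be the $Q$-probability of the answer ``yes'' given \emph{all} earlier answers. It is a ratio of probabilities of product sets, so we can compute it. Define
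\[
\Phi(\theta)=\E_{x\sim Q}\min\Big(1,\sum_{\kappa\in A(x)}H^2(q_\kappa(x),\theta_\kappa)\Big).
\]
By Lemma~\ref{lem:chain}, $\Phi(\theta)/10\le H^2(Q,R_\theta)\le12\,\Phi(\theta)$.

Restrict the parameters to multiples of $1/J$, where $J=\lceil nk/\eps\rceil$. Rounding to this grid moves a Bayes net by at most $\eps$ in total variation. So some grid vector $\theta^*$ has $\Phi(\theta^*)=O(\min_PH^2(Q,P)+\eps)$. Draw $x^1,\dots,x^m$ from $Q$, with $m=\Theta(\eps^{-2}(nk^{d+1}\log J+\log(1/\delta)))$. By Hoeffding's inequality and a union bound, with probability $1-\delta$ the empirical version $\wh\Phi$ is within $\eps$ of $\Phi$ on all grid vectors. It therefore suffices to minimize $\wh\Phi$ over the grid to within a factor $4$.

Consider the following linear program. For each $\kappa$ it has a probability distribution $(\lambda_{\kappa\vartheta})_\vartheta$ on grid values. For each $j\le m$ it has $f_j\in[0,1]$, and for each $\kappa\in A(x^j)$ it has variables $0\le s_{j\kappa\vartheta}\le\lambda_{\kappa\vartheta}$ with $\sum_\vartheta s_{j\kappa\vartheta}=1-f_j$. The objective is to minimize
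\[
\frac1m\sum_j\Big(f_j+\sum_{\kappa\in A(x^j)}\sum_\vartheta s_{j\kappa\vartheta}\,H^2(q_\kappa(x^j),\vartheta)\Big).
\]
Taking point masses and $f_j\in\{0,1\}$ shows that the optimum is at most $\min_\theta\wh\Phi(\theta)$.

Solve the program and let $\wh\theta_\kappa$ be a grid value that is a median of $\lambda_\kappa$. If $f_j\ge1/4$, then the $j$th term of $\wh\Phi(\wh\theta)$ is at most $1\le4f_j$. Otherwise, fix $\kappa\in A(x^j)$. The values $\vartheta$ at or beyond $\wh\theta_\kappa$, as seen from $q_\kappa(x^j)$, have $\lambda_\kappa$-mass at least $1/2$, and hence $s_{j\kappa}$-mass at least $1/4$. Thus
\[
H^2(q_\kappa(x^j),\wh\theta_\kappa)\le4\sum_\vartheta s_{j\kappa\vartheta}\,H^2(q_\kappa(x^j),\vartheta).
\]
So $\wh\Phi(\wh\theta)$ is at most four times the optimum, and we output $R=R_{\wh\theta}$.
\end{proof}

\subsection{Trees and Bounded Treewidth}

\begin{proof}[Proof of Theorems~\ref{thm:tree} and~\ref{thm:tw}]
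In the case of a tree, orient it away from any root to obtain $G$. Let $P$ be a Bayes net on $G$ attaining $\OPT$. It is a model on the question tree of Lemma~\ref{lem:compile}. So Theorem~\ref{thm:qt} gives a model $Q$ with $H^2(\mu,Q)=O(\OPT+\rho+\eps)$, and the same bound follows for $H^2(Q,P)$. We can sample from $Q$ and evaluate it on product sets. Theorem~\ref{thm:proper} then gives $R$ on $G$ with $H^2(Q,R)=O(\OPT+\rho+\eps)$. Run both steps with failure probability $\delta/2$, and apply the triangle inequality.
\end{proof}

\section{A Lower Bound for Low-Order Marginals}\label{sec:lb}

In Theorem~\ref{thm:lb}, $\mu$ is a corruption of $P$ and $P'$ is an uncorrupted model. An algorithm that sees only $r$-wise marginals, up to inverse-polynomial error, may receive the same input from both. Its output is then at distance at least $1/4$ from $P$ or from $P'$.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
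Let $r$ be large, let $\beta=\rho/r$, and let $B=2^s$ be the least power of two with $B\ge r^4/\rho^2$. Let $T$ be the complete binary tree of depth $rs$. Since $\rho$ is fixed, $\log n=\Theta(r\log r)$. Call the vertices at depths $0,s,\dots,(r-1)s$ \emph{gates}.

Each vertex is dead or live. A live internal vertex has state \emph{left}, \emph{right} or \emph{both}, which says which of its children are live. The root is live, and the children of a dead vertex are dead. A live gate chooses \emph{both} with probability $\beta$, and is then called \emph{heavy}; otherwise it chooses \emph{left} or \emph{right} uniformly. Any other live internal vertex chooses \emph{both} if its parent did, and otherwise \emph{left} or \emph{right} uniformly. A live leaf $i$ carries a sign $x_i$, which is $+1$ under $P$ and uniform under $P'$. Both distributions are $T$-structured, with at most four states per vertex. Some leaf is always live, so $\TV(P,P')\ge1/2$.

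Let $\zeta=(1-\beta)/(\beta B)$. Let $m_i$ be the number of heavy gates above leaf $i$, and define
\[
Z=\sum_{i\text{ live leaf}}x_i\,(-\zeta)^{m_i}.
\]
Let $\bar Z$ be $Z$ clipped to $[-1,1]$, and let $\mu=(1+\bar Z)P'$. Flipping all signs negates $\bar Z$, so $\mu$ is a probability distribution. If no gate is heavy, there is one live leaf $i$ and $Z=x_i$. So $\mu$ and $P$ agree on this event, which has probability $(1-\beta)^r\ge1-\rho$. Hence $\TV(\mu,P)\le\rho$.

We claim that $\E_{P'}[Zf]=0$ whenever $f$ depends on at most $r$ coordinates. Consider the term of leaf $i$. If $i$ is not among those coordinates, averaging over its sign gives zero. Otherwise, condition on $i$ being live. Split the other vertices into $r$ groups, putting $u$ in group $l\in\{0,\dots,r-1\}$ if its lowest common ancestor with $i$ has depth in $[ls,(l+1)s)$. The groups and the sign $x_i$ are conditionally independent, because a live gate chooses its state afresh. Some group contains no coordinate of $f$. In that group, the gate above $i$ is heavy or not with odds $\beta:(1-\beta)/B$. Its factor in $(-\zeta)^{m_i}$ therefore has mean zero, which proves the claim.

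It remains to bound the effect of clipping. Given everything except the signs, $Z$ is a Rademacher sum with variance $\sum_{i\text{ live}}\zeta^{2m_i}$. A heavy gate has $B$ live descendants $s$ levels below it, and any other live gate has one. Also $B\zeta^2\le1/(\beta^2B)\le1/r^2$. By induction from the leaves, the variance is at most $1$, and it is at most $1/r^2$ if some gate is heavy. If none is heavy, $|Z|=1$. Hoeffding's inequality gives $P'(|Z|>1)\le2e^{-r^2/2}$. Since $|Z|\le n$, every $f$ as above with $|f|\le1$ satisfies
\[
|\E_\mu f-\E_{P'}f|=|\E_{P'}[(\bar Z-Z)f]|\le2n\,e^{-r^2/2},
\]
which is superpolynomially small in $n$.
\end{proof}

\appendix
\section{Proofs of Background}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:compile}]
A graph of treewidth at most $\omega$ has a set of at most $\omega+1$ vertices whose removal leaves components with at most half the vertices \cite{RS86}. In a tree, one vertex suffices. Find such a set in the moral graph by exhaustive search, arrange it as a path, and hang the recursively treated components below its last vertex. The resulting rooted tree $F$ has at most $s\log_2(2n)$ vertices on each root-to-leaf path. Every clique of the moral graph lies on such a path.

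Let $\mathrm{anc}(v)$ be the set of proper ancestors of $v$ in $F$. Given $x_{\mathrm{anc}(v)}$, the density of a Bayes net $P$ on $G$ is a function of the $F$-subtree of $v$ times a function of the other vertices. The chain rule in a top-down order of $F$ therefore gives
\[
P(x)=\prod_vP(x_v\mid x_{\mathrm{anc}(v)}).
\]

For each $v$, each $z\in\Sigma^{\mathrm{anc}(v)}$ and each $a<k$, create the question ``is $x_v=a$?'', asked when $x_{\mathrm{anc}(v)}=z$ and $x_v\ge a$. For $a>1$, its parent is the answer ``no'' for $a-1$. For $a=1$, its parent is the answer that determines the last coordinate of $z$, or the root if $v$ has no ancestor. There are at most $nk^{s\log_2(2n)}=M_0$ questions. The models are exactly the distributions with the displayed factorization. Probabilities of product sets are obtained by summing out the variables from the leaves of $F$ upward.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
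All expectations are under $P$. Let $\Delta_i$ be the $i$th term of $S$, and let $Z_i=Q(x_{\le i})/P(x_{\le i})$ with $Z_0=1$. Then $\E[\sqrt{Z_i}\mid x_{<i}]=\sqrt{Z_{i-1}}(1-\Delta_i)$. For every stopping time $\tau\le m$, it follows that
\[
D_\tau:=1-\E\sqrt{Z_\tau}=\E\sum_{i\le\tau}\sqrt{Z_{i-1}}\,\Delta_i\le D_m=H^2(P,Q).
\]
Since $\E Z_\tau\le1$, we also have $\E(\sqrt{Z_\tau}-1)^2\le2D_\tau$.

For the first inequality, stop when $Z_i<1/4$. By the last bound, this happens with probability at most $8H^2(P,Q)$. If it never happens, then $S\le2\sum_i\sqrt{Z_{i-1}}\,\Delta_i$. Hence $\E\min(1,S)\le10H^2(P,Q)$.

For the second, let $\tau$ be the least $i\ge0$ such that $i=m$, or $Z_i>4$, or $\Delta_1+\dots+\Delta_{i+1}>1$. This is a stopping time because $\Delta_{i+1}$ depends only on $x_{\le i}$. By construction, $D_\tau\le2\,\E\min(1,S)$. If $\tau<m$, there are two cases. Either $Z_\tau>4$, and then $\sqrt{Z_\tau}\le2(\sqrt{Z_\tau}-1)^2$; or $\sqrt{Z_\tau}\le2$ and $S>1$. Therefore
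\[
H^2(P,Q)\le D_\tau+\E\big[\sqrt{Z_\tau}\,\one_{\tau<m}\big]\le5D_\tau+2P(S>1)\le12\,\E\min(1,S).\qedhere
\]
\end{proof}

\end{document}
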